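# High-frequency asymptotics for fractal scatterers and drums: the Koch snowflake with remainder $O(k^{1+\varepsilon})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the scattering phase of a sound-soft fractal obstacle in the plane, and the eigenvalue counting function of a fractal drum, as the wavenumber $k$ tends to infinity. For the Koch snowflake we prove that each is the sum of the Weyl term, a term $k^d$ times a continuous periodic function of $\log k$, and a remainder $O(k^{1+\varepsilon})$. Here $d=\log4/\log3$, and no wavenumbers are excluded. For a class of lattice self-similar boundaries we obtain an expansion over the complex dimensions. The main step is a bound on the spectral shift caused by a cut. In a simply connected John domain, a Dirichlet condition on a line segment changes the counting function by $O(k^{1+\varepsilon})$, whatever the dimension of the boundary. The proof uses a unique continuation estimate for many solutions at once, derived from their quaternionic Wronskian.

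## 1 Introduction

The subject of this paper is the behaviour of solutions of $(\Delta+k^2)u=0$, for large $k$, near a sound-soft fractal boundary in the plane. For fixed $k$, Caetano et al. [4] formulate scattering by such obstacles as an integral equation and solve it numerically. Their main examples are attractors of iterated function systems (IFSs), among them the Koch curve and the Koch snowflake. We ask how the same obstacles respond as $k\to\infty$.

We study two quantities. One is the scattering phase $\xi_K(k)$ of an obstacle $K$. The other is its interior counterpart, the number $N_U(k)$ of Dirichlet eigenvalues below $k^2$ of a bounded open set $U$.

Berry [1] proposed that a boundary of dimension $d$ contributes a term of order $k^d$ to Weyl's law. Brossard and Carmona [3] showed that $d$ should be the Minkowski dimension, and Lapidus [12] proved the corresponding bound $O(k^d)$. The modified Weyl–Berry conjecture on the coefficient fails in general [14], even for simply connected domains [22]. For self-similar boundaries of lattice type, Lapidus [13] conjectured a second term equal to $k^d$ times a periodic function of $\log k$. The Koch snowflake is the standard test case.

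Such terms have been found for drums made of disjoint, or almost disconnected, cavities [8, 9, 11, 15, 16]. For the snowflake, log-periodic expansions are known for the heat equation [7, 10], but these determine only averages over $k$. To our knowledge, the best previous estimate of the remainder in Weyl's law for the snowflake is $O(k^d)$.

Our principal result, Theorem 5.5, is the following. Let $\Sigma$ be the open Koch snowflake and $d=\log4/\log3\approx1.26$. There is a continuous $1$-periodic function $g$, with positive mean, such that for every $\varepsilon>0$

$$
\begin{aligned}
N_\Sigma(k)&=\frac{|\Sigma|}{4\pi}k^2-k^d\,g(\log_3k)+O(k^{1+\varepsilon}),\\
\xi_{\overline\Sigma}(k)&=\frac{|\Sigma|}{4\pi}k^2+k^d\,g\big(\log_3k-\tfrac12\big)+O(k^{1+\varepsilon}).
\end{aligned}\tag{1.1}
$$

Apart from the $\varepsilon$, the remainder is of the size that occurs for a smooth boundary. Theorem 5.3 treats other lattice self-similar boundaries, with one term for each sufficiently large complex dimension.

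The difficulty is as follows. At wavenumber $k$ the boundary layer of $\Sigma$ consists of about $k^d$ congruent cells, each a wavelength across. If they resonated together, $N_\Sigma$ would jump by an amount comparable to the second term in (1.1). This does happen for disjoint cavities, where $g$ is discontinuous [15], and estimates that average over $k$ cannot exclude it.

We exclude it in Theorem 4.1, which is the key result. If $\Omega$ is a bounded simply connected John domain and $\gamma$ is a finite union of segments, then

$$0\le N_\Omega(k)-N_{\Omega\setminus\gamma}(k)\le C_\varepsilon k^{1+\varepsilon},\qquad k\ge1.\tag{1.2}$$

Subtracting the Weyl laws of the two domains gives only $O(k^d)$. The exponent $1$ cannot be lowered, because a segment in $\Omega$ changes the heat trace by an amount of order $t^{-1/2}$. With (1.2) we can cut $\Sigma$ into similar pieces at negligible cost, and the renewal method of Levitin and Vassiliev [15] applies.

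The left-hand difference in (1.2) is the dimension of a space of Helmholtz solutions. As in the work of Bourgain and Klein [2] on the density of states, we bound this dimension by imposing vanishing conditions and propagating smallness. For one solution, propagation across a region of size $r$ costs a factor $\exp(Ck^2r^2)$, up to logarithms in the exponent, and this is too much. We show that the Wronskian of $n$ solutions pays this cost only once.

The identity responsible is the local form of the quaternionic Plücker formula of Ferus, Leschke, Pedit and Pinkall [6]. We rederive it in §3.1. We combine it with a reflection principle at the boundary (Lemma 3.3), a lower bound for Wronskians (Lemma 3.4), and an induction over scales (§4).

Some questions remain. We do not prove that $g$ is non-constant or everywhere positive, which the conjecture of [13] also predicts. The method is planar, uses the Dirichlet condition, and needs a connected boundary, so it does not cover the Cantor dusts of [4].

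## 2 Preliminaries

We identify $\mathbb R^2$ with $\mathbb C$. The open disc of centre $z$ and radius $r$ is $B(z,r)$, and $B_r:=B(0,r)$. The letters $C,c$ denote positive constants independent of $k$. They may depend on $\varepsilon$ and on the geometry.

### 2.1 IFS attractors, cuts and John domains

An IFS is a family of contracting similarities $s_1,\dots,s_M$, with ratios $\rho_m$ and attractor $\Gamma$. We assume the open set condition (OSC), so that $d=\dim\Gamma$ solves $\sum\rho_m^d=1$. For a word $w$ we write $s_w$ for the corresponding composition and $\rho_w$ for its ratio. The IFS is *lattice*, with span $\Lambda$, if $\rho_m=e^{-\nu_m\Lambda}$ for positive integers $\nu_m$ with greatest common divisor $1$.

For $1\le a<2$, a compact set $\gamma$ is an *$a$-cut* if it can be covered by $Cr^{-a}$ discs of radius $r$, for every $0<r\le1$. Finite unions of segments and circles are $1$-cuts.

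Let $\Omega$ be a bounded simply connected domain, or a domain whose complement is a non-degenerate continuum. Let $f$ map $B_1$ conformally onto $\Omega$ in the first case, and onto $\Omega\cup\{\infty\}$ with $f(0)=\infty$ in the second. Put $F(w):=f(e^{\mathrm iw})$. We call $\Omega$ a *John domain* if, for some $0<\beta\le1$,

$$|F'(x'+\mathrm iy')|\le C(y'/y)^{\beta-1}|F'(x+\mathrm iy)|,\qquad 0<y'\le y\le2,\quad |x-x'|\le y.\tag{2.1}$$

For bounded $\Omega$ this is equivalent to the usual definition [18, Thm 5.2].

Both sides of a quasicircle are John domains; for the exterior, apply an inversion. So is the complement of a quasi-arc. Indeed, it is the image of the exterior of a quasicircle under a Joukowski map, whose derivative at $F(x'+\mathrm iy')$ is at most a constant times its derivative at $F(x+\mathrm iy)$ in modulus. In particular the interior and exterior of the Koch snowflake, and the complement of the Koch curve, are John domains.

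For $0<\eta\le1$ put $\Omega_\eta:=f(B_{e^{-\eta}})\setminus\{\infty\}$. These domains have analytic boundaries and increase to $\Omega$ as $\eta\to0$. Let $D^+$ be the upper half of $B_1$.

**Lemma 2.1.** *Let $\Omega$ be a John domain and write $\delta:=\operatorname{dist}(\cdot,\partial\Omega_\eta)$. There are $A\ge4$ and $r_0,\kappa>0$, independent of $\eta$, with the following property. If $z\in\Omega_\eta$ and $\delta(z)\le r\le r_0$, there is a map $\Phi$, conformal near $\overline{D^+}$, such that:*

1. *$\Phi(D^+)\subset\Omega_\eta\cap B(z,Ar/4)$ and $\Phi([-1,1])\subset\partial\Omega_\eta$;*
2. *for $w\in\overline{D^+}$ with $v:=\operatorname{Im}w>0$,*
$$A^{-1}rv^A\le\delta(\Phi(w))\le Arv^\beta,\qquad A^{-1}\delta(\Phi(w))\le v|\Phi'(w)|\le A\delta(\Phi(w)),$$
*and $\delta(\Phi(w))\ge2r$ if $v\ge1/2$;*
3. *$B(z,32\kappa\delta(z))\subset\Phi(D^+\cap B_{1/2})$.*

*Proof.* Replace $F$ by $F(\cdot+\mathrm i\eta)$. Since $\beta\le1$, this preserves (2.1) for $y\le1$. By Koebe's theorems, $\delta(F(x+\mathrm iy))\asymp y|F'(x+\mathrm iy)|$, and the left-hand side of (2.1) is at least $c(y'/y)^C|F'(x+\mathrm iy)|$.

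Write $z=F(x+\mathrm iy_0)$ and fix a large constant $A_0$. If $r_0$ is small, there is $y\in(y_0,1)$ with $y|F'(x+\mathrm iy)|=A_0r$. The lower bound just stated forces $y_0\le y/4$. Put $\Phi(w):=F(x+yw)$. Part 2 follows from the two bounds on $F'$, and part 1 by integrating (2.1). Part 3 follows from Koebe's quarter theorem. ∎

### 2.2 Counting functions and the scattering phase

For a bounded open set $U$ put
$$E_U(k):=\frac{|U|}{4\pi}k^2-N_U(k).$$
It is known ([12]; see also [19, §3.2]) that

$$E_U(k)=O(k^{a+\varepsilon})\quad\text{if }\partial U\text{ is contained in an }a\text{-cut.}\tag{2.2}$$

Let $\Omega$ be a John domain and $B$ an open disc containing $\partial\Omega$. Let $V$ be the closure in $H^1(B)$ of the restrictions of the real functions in $C_0^\infty(\Omega)$. We write $N^+(k)$ for the largest dimension of a subspace of $V$ on which
$$Q_k(u):=\int_B\big(|\nabla u|^2-k^2u^2\big)$$
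is negative definite. If $\Omega$ is bounded then $N^+=N_\Omega$. Otherwise $N^+$ counts the eigenvalues of $\Omega\cap B$ with a Neumann condition on $\partial B$.

If $\Omega=\mathbb C\setminus K$ is unbounded, the *scattering phase* $\xi_K$ is the spectral shift function, normalised by
$$\operatorname{Tr}\big(e^{t\Delta}-e^{t\Delta_\Omega}\big)=\int_0^\infty\xi_K(k)\,2tk\,e^{-tk^2}\,dk,$$
where the Dirichlet semigroup is extended by zero. It is continuous for $k>0$, and the scattering matrix satisfies $\det S(k)=e^{-2\pi\mathrm i\xi_K(k)}$.

The spectral shift function is monotone with respect to quadratic forms [21, Chap. 8]. Decoupling along $\partial B$ therefore gives

$$\xi^{\rm N}(k)-N^+(k)\le\xi_K(k)\le\xi^{\rm D}(k)-N_{B\setminus K}(k),\tag{2.3}$$

where $\xi^{\rm D}$ and $\xi^{\rm N}$ are the scattering phases of the sound-soft and sound-hard disc $B$. By separation of variables, both equal $|B|k^2/4\pi+O(k)$. See [5, 17] for much more general results.

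### 2.3 Local estimates

If $\Delta u+\mu^2u=0$, then $e^{\mu t}u(z)$ is harmonic in three variables. Interior estimates for harmonic functions give, for any derivative $D^l$ of order $l$,

$$|D^lu(z)|\le\big(C(l+1)/\varrho\big)^{l+1}\|u\|_{L^2(B(z,\varrho))},\qquad\mu\varrho\le1.\tag{2.4}$$

Suppose that $|u|\le1$ on $B_5$. The spherical mean squares of a harmonic function are log-convex in the logarithm of the radius. Hence, for $0<\varrho\le1$,

$$\sup_{B_2}|u|\le Ce^{4\mu}\Big(\sup_{B_\varrho}|u|\Big)^\theta,\qquad\theta=\frac{\log(4/3)}{\log(4/\varrho)}.\tag{2.5}$$

The expansion in spherical harmonics also shows that

$$\sup_{B_2}|u|\le Ce^{4\mu}(3/4)^L\quad\text{if }u\text{ vanishes to order }L\text{ at }0.\tag{2.6}$$

For real $u$, the equation reduces vanishing to order $L$ to fewer than $2L$ real linear conditions.

## 3 Wronskians of Helmholtz solutions

Let $\mathbb H=\mathbb C\oplus\mathrm j\mathbb C$ be the quaternions, so that $\mathrm jc=\bar c\,\mathrm j$ for $c\in\mathbb C$. We apply $\partial=\frac12(\partial_x-\mathrm i\partial_y)$ and $\bar\partial=\frac12(\partial_x+\mathrm i\partial_y)$ to $\mathbb H$-valued functions, with $\mathrm i$ acting on the left. For a smooth complex function $q$, the solutions of

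$$\bar\partial\psi=\mathrm jq\psi\tag{3.1}$$

form a right vector space over $\mathbb H$.

When $q=k/2$, every solution satisfies $\Delta\psi+k^2\psi=0$. Conversely, a real Helmholtz solution $u$ gives a solution

$$\psi_u:=(2\partial u+k\,\mathrm ju)\,\mathrm i,\qquad|\psi_u|^2=|\nabla u|^2+k^2u^2.\tag{3.2}$$

### 3.1 The Plücker inequality

The next two lemmas express in coordinates the computation behind the Plücker formula of [6].

**Lemma 3.1.** *Let $\phi$ be a nowhere vanishing solution of (3.1), and write $\partial\phi\,\phi^{-1}=\alpha-\mathrm j\tilde q$ with $\alpha,\tilde q$ complex. For any solution $\psi$ put $\tilde\psi:=\partial\psi-(\alpha-\mathrm j\tilde q)\psi$. Then*

$$(\phi^{-1}\psi)_x=\phi^{-1}\tilde\psi,\qquad(\phi^{-1}\psi)_y=\phi^{-1}\mathrm i\tilde\psi,\tag{3.3}$$

$$\bar\partial\tilde\psi=\mathrm j\tilde q\tilde\psi,\qquad2\partial\log|\phi|=\alpha,\qquad\Delta\log|\phi|=2|\tilde q|^2-2|q|^2.\tag{3.4}$$

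*Proof.* Since $\partial_x=\partial+\bar\partial$ and $\partial_y=\mathrm i(\partial-\bar\partial)$,
$$X:=\phi_x\phi^{-1}=\alpha+\mathrm j(q-\tilde q),\qquad Y:=\phi_y\phi^{-1}=\mathrm i\alpha+\mathrm j\,\mathrm i(q+\tilde q).$$
Likewise $\psi_x-X\psi=\tilde\psi$ and $\psi_y-Y\psi=\mathrm i\tilde\psi$, which is (3.3). Equating mixed derivatives in (3.3) gives
$$2\mathrm i\bar\partial\tilde\psi=(X\mathrm i-Y)\tilde\psi=2\mathrm i\,\mathrm j\tilde q\tilde\psi.$$
Next, $\nabla\log|\phi|=(\operatorname{Re}X,\operatorname{Re}Y)$, so $2\partial\log|\phi|=\alpha$. Finally, the complex part of the identity $Y_x-X_y=XY-YX$ reads $\bar\partial\alpha=|\tilde q|^2-|q|^2$. ∎

For a square quaternionic matrix, let $\operatorname{Det}$ be the product of its singular values. This is the fourth root of the determinant of the associated real matrix. It is multiplicative, and for a triangular matrix it is the product of the moduli of the diagonal entries.

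Let $\psi_1,\dots,\psi_n$ be $\mathbb H$-independent solutions of (3.1) with $q=q_0:=k/2$, on a connected open set. Put $W_0:=1$ and
$$W_p:=\operatorname{Det}\big(\partial^{l-1}\psi_b\big)_{1\le l,b\le p},\qquad1\le p\le n.$$
Each $W_p^4$ is real-analytic.

We apply Lemma 3.1 repeatedly. Put $\psi^{[0]}:=\psi$. At step $l$ take $\phi=\psi_l^{[l-1]}$, and denote the resulting $\alpha,\tilde q,\tilde\psi$ by $\alpha_l,q_l,\psi^{[l]}$. Then $\psi_b^{[l]}=0$ for $b\le l$, and

$$\partial\psi^{[l]}=\psi^{[l+1]}+(\alpha_{l+1}-\mathrm jq_{l+1})\psi^{[l]},\qquad\bar\partial\psi^{[l]}=\mathrm jq_l\psi^{[l]}.\tag{3.5}$$

**Lemma 3.2.** *No $W_p$ vanishes identically. Away from the zeros of $W_1,\dots,W_p$, the first $p$ steps are defined, and*

$$W_p=\prod_{l=1}^p|\psi_l^{[l-1]}|,\qquad|\alpha_p|=\Big|\nabla\log\frac{W_p}{W_{p-1}}\Big|,\qquad\Delta\log W_p=2|q_p|^2-\frac{k^2}2.\tag{3.6}$$

*The function $\log W_p+k^2|z|^2/8$ is subharmonic.*

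*Proof.* For $e=e'+\mathrm je''$, with $e',e''$ complex,
$$\partial(e\chi)=(\partial e)\chi+e'\partial\chi+\mathrm je''\bar\partial\chi.$$
Also $\bar\partial\psi=\mathrm jq_0\psi$, and $\bar\partial\partial^l\psi=-q_0^2\partial^{l-1}\psi$ for $l\ge1$. By induction, $\psi^{[l]}$ equals $\partial^l\psi$ plus a left linear combination of $\psi,\dots,\partial^{l-1}\psi$, with coefficients independent of $\psi$. Thus the triangular matrix $(\psi_b^{[l-1]})$ is a unipotent matrix times $(\partial^{l-1}\psi_b)$. This gives the product formula, and the rest of (3.6) follows from (3.4).

By (3.3), on a disc the kernel of $\psi\mapsto\tilde\psi$ is $\phi\mathbb H$. If $W_p$ were the first to vanish identically, $\psi_p$ would therefore be a combination of $\psi_1,\dots,\psi_{p-1}$ on some disc. Analyticity would then contradict independence.

By continuity, $\Delta\log W_p\ge-k^2/2$ wherever $W_p>0$. A continuous function into $[-\infty,\infty)$ that is subharmonic where it is finite is subharmonic. This proves the last claim. ∎

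The lower bound $-k^2/2$ does not depend on $p$. This is the source of the gain in §4.

### 3.2 Reflection in a sound-soft boundary

**Lemma 3.3.** *Let $\Phi$ be conformal near $\overline{D^+}$. Let $u_1,\dots,u_n$ be real Helmholtz solutions in $\Phi(D^+)$, smooth up to the boundary and zero on $\Phi([-1,1])$. Suppose that the Wronskian $W_n$ of $\psi_{u_1},\dots,\psi_{u_n}$ is not identically zero. Put*
$$\Theta:=\log W_n\circ\Phi+\tfrac12n(n+1)\log|\Phi'|,$$
*and extend $\Theta$ and $|\Phi'|$ evenly across the real axis. Then $\Delta\Theta\ge-\frac12k^2|\Phi'|^2$ in $B_1$, in the sense of distributions.*

*Proof.* Off the real axis this is Lemma 3.2. As in that lemma, the zeros of $W_n$ cause no difficulty. It therefore suffices to show that $\Theta_y=0$ at real points where $W_n\circ\Phi>0$. By subharmonicity, no $W_p$ vanishes on a boundary arc. So, by continuity, we may assume that all the $W_p$ are positive near the point considered.

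We claim that $(\Phi')^{l+1}\,(\psi^{[l]}\circ\Phi)$ is real on the axis, for each $\psi=\psi_{u_b}$. For $l=0$, the boundary condition gives $u_b=0$ and $\operatorname{Re}(\Phi'\partial u_b)=0$, and the claim follows from (3.2).

Suppose it holds for $l$, and put $\phi=\psi_{l+1}^{[l]}$. Then $(\phi^{-1}\psi^{[l]})\circ\Phi$ is real on the axis. So is its derivative along the axis, which by (3.3) equals
$$\phi^{-1}\Phi'\psi^{[l+1]}=\big((\Phi')^{l+1}\phi\big)^{-1}(\Phi')^{l+2}\psi^{[l+1]}.$$
This proves the claim for $l+1$.

Now $\Theta=\sum_{l=1}^n\log|\chi_l|$, where $\chi_l:=(\Phi')^l\,(\psi_l^{[l-1]}\circ\Phi)$. Each $\chi=\chi_l$ is real on the axis and solves an equation $\bar\partial\chi=\mathrm jq\chi$ with $q$ complex. Hence
$$\chi_y\chi^{-1}=\mathrm i\chi_x\chi^{-1}-2\mathrm i\,\mathrm jq.$$
On the axis the right-hand side has zero real part, so $\partial_y\log|\chi|=0$. ∎

### 3.3 A lower bound

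We need to know that solutions which are quantitatively independent have a Wronskian that is not too small. The proof is self-improving, in the manner of Nevanlinna's lemma on the logarithmic derivative.

**Lemma 3.4.** *Let $\mathcal G$ be an $n$-dimensional quaternionic Hilbert space of solutions of (3.1) in $B_8$, with constant $q=\mu/2\geq0$. Let $\sigma\ge\max(\mu,n,2)$, and suppose that*
$$\sup_{B_8}|\psi|\le\|\psi\|\le e^\sigma\sup_{B_1}|\psi|,\qquad\psi\in\mathcal G.$$
*Then the Wronskian of an orthonormal basis satisfies $\sup_{B_1}W_n\ge\exp(-Cn\sigma\log\sigma)$, with $C$ absolute.*

*Proof.* Put
$$T:=\max\Big(\sigma^3,\ \max_{p\le n}\big(-\sup_{B_1}\log W_p\big)\Big),$$
which is finite by Lemma 3.2. By (2.4), the subharmonic function $v_p:=\log W_p+\mu^2|z|^2/8$ is at most $CT$ on $B_7$. Its supremum on $B_1$ is at least $-T$. The Riesz decomposition therefore gives
$$\int_{B_2}|\nabla v_p|+(\Delta v_p)(B_2)\le CT.$$
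By (3.6), the function $\Xi:=1+\mu+\sum_{p=1}^n(|\alpha_p|+|q_p|)$ satisfies $\int_{B_2}\Xi\le CT^2$.

Let $\varrho:=cT^{-2}$ with $c$ small. By Fubini's theorem there is $z_0\in B_1$, not a zero of any $W_p$, such that
$$\int_{B(z_0,\varrho)}\frac{\Xi(z)}{|z-z_0|}\,dA(z)\le\pi.$$
So, for at least half of the radii of $B(z_0,\varrho)$, the integral of $\Xi$ along the radius is at most $1$. No $W_p$ vanishes on such a radius, because $|\nabla\log W_p|\le\Xi$.

Fix $p$, and let $\psi$ be a unit vector in the span of the first $p$ basis vectors. Put $\Psi:=(\psi^{[0]},\dots,\psi^{[p-1]})$. Since $\psi^{[p]}=0$, (3.5) gives $|\nabla\Psi|\le C\Xi|\Psi|$. By Gronwall's inequality, $|\psi|\le C|\Psi(z_0)|$ on half of the circle $\partial B(z_0,\varrho)$.

On the rest of the circle $|\psi|\le1$. Also $\log|\psi|+\mu^2|z-z_0|^2/8$ is subharmonic, by the case $p=1$ of Lemma 3.2. The Poisson integral thus gives
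$$|\psi|\le C|\Psi(z_0)|^{1/6}\quad\text{on }B(z_0,\varrho/2).$$
Since $\sup_{B(z_0,2)}|\psi|\ge e^{-\sigma}$, (2.5) yields
$$|\Psi(z_0)|\ge\exp(-C\sigma\log T).$$

This bounds from below every singular value of the map $\psi\mapsto\Psi(z_0)$, whose determinant is $W_p(z_0)$. Hence
$$-\sup_{B_1}\log W_p\le Cn\sigma\log T\qquad\text{for all }p\le n.$$
In particular $T\le\max(\sigma^3,C\sigma^2\log T)$. So $\log T\le C\log\sigma$, and the lemma follows. ∎

## 4 The spectral shift produced by a cut

**Theorem 4.1.** *Let $\Omega$ be a John domain, let $B$ and $N^+$ be as in §2.2, and let $\gamma$ be an $a$-cut. Then, for every $\varepsilon>0$,*
$$0\le N^+(k)-N_{(\Omega\cap B)\setminus\gamma}(k)\le Ck^{a+\varepsilon},\qquad k\ge1.$$

The lower bound is domain monotonicity. For the upper bound, note that $N^+(k)$ is the supremum over $\eta$ of the same quantity for $\Omega_\eta$. Also, replacing $\Omega$ by $\Omega_\eta$ can only decrease the subtracted term. It therefore suffices to treat $\Omega_\eta$, with constants independent of small $\eta$.

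Until the theorem is proved we write $\Omega$ for $\Omega_\eta$, put $\delta:=\operatorname{dist}(\cdot,\partial\Omega)$, and assume that $k$ is large. The boundary is now analytic, so solutions that vanish on it are smooth up to it.

Let $X$ be a disc. We call a real Euclidean space $\mathcal F$ of functions *admissible on $X$* if $\dim\mathcal F\le k^3$ and every $u\in\mathcal F$ has the following properties:

- it solves $\Delta u+k^2u=0$ in $\Omega\cap X$;
- it vanishes on $\partial\Omega\cap X$;
- it satisfies $\|u\|_{L^2(\Omega\cap X)}\le\|u\|$.

### 4.1 Propagation of smallness

The following proposition says that smallness passes from the interior towards the boundary, outside a subspace of small codimension. The constants $A,r_0,\kappa$ are those of Lemma 2.1.

**Proposition 4.2.** *Let $z\in\Omega$, and suppose that*
$$\delta(z)\le r\le r_0,\qquad k^{-2}\le t\le\kappa\delta(z),\qquad\max(kr,\log^2k)\le\sigma\le k^2.$$
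*Let $\mathcal F$ be admissible on $B(z,Ar)$, and suppose that*

$$|u|\le e^{-\sigma\log^2k}\|u\|\quad\text{on }\Omega\cap B(z,Ar)\cap\{\delta\ge r\},\qquad u\in\mathcal F.\tag{4.1}$$

*Then $\sup_{B(z,t)}|u|\le e^{-\sigma}\|u\|$ on a subspace of $\mathcal F$ of codimension at most $4k^2r^2/\sigma$.*

*Proof.* Put $n:=\lceil k^2r^2/\sigma\rceil$, so that $n\le\sigma+1$ and $k^2r^2\le n\sigma$. Consider the map $u\mapsto\psi_u$ from $\mathcal F$ to $L^2(B(z,2t);\mathbb H)$. If at most $4(n-1)$ of its singular values exceed $e^{-2\sigma}$, the conclusion follows from (2.4). We suppose otherwise and derive a contradiction.

*Step 1: a large Wronskian.* Let $u_1,\dots,u_D$ be an orthonormal basis of $\mathcal F$. For $h\in\mathbb H^D$ put $\psi_h:=\sum_b\psi_{u_b}h_b$. The map $h\mapsto\psi_h$ is $\mathbb H$-linear and extends the previous one. Its real singular values are its quaternionic ones, each repeated four times. So there is an $n$-dimensional quaternionic subspace $\mathcal G\subset\mathbb H^D$ on which
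$$\|\psi_h\|_{L^2(B(z,2t))}\ge e^{-2\sigma}|h|.$$
By (2.4), $\sup_{B(z,16t)}|\psi_h|\le k^C|h|$.

Rescale $B(z,2t)$ to $B_1$, and apply Lemma 3.4 with the norm $k^C|h|$, with $\mu=2kt$, and with $3\sigma$ in place of $\sigma$. We obtain $z_0\in B(z,2t)$ for which the $n\times D$ matrix $J:=(\partial^{l-1}\psi_{u_b}(z_0))$, restricted to $\mathcal G$, has determinant at least $\exp(-Cn\sigma\log k)$. The product of the $n$ singular values of $J$ is at least as large.

Now select $n$ columns of $J$ in turn, each time taking the column furthest from the span of those already chosen. The $p$th distance is at least $D^{-1/2}$ times the $p$th singular value. The product of these distances is the determinant of the chosen columns. After relabelling, the Wronskian $W$ of $\psi_{u_1},\dots,\psi_{u_n}$ therefore satisfies
$$\log W(z_0)\ge-Cn\sigma\log k.$$

Take $\Phi$ from Lemma 2.1, define $\Theta$ as in Lemma 3.3, and put $w_0:=\Phi^{-1}(z_0)$. Lemma 2.1 gives $|w_0|\le1/2$, $\operatorname{Im}w_0\ge k^{-C}$ and $|\Phi'(w_0)|\ge k^{-C}$. Thus

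$$\Theta(w_0)\ge-Cn\sigma\log k.\tag{4.2}$$

*Step 2: a small Wronskian.* Let $|w|=1$ and $v=\operatorname{Im}w>0$. Estimate the entries of the Wronskian at $\Phi(w)$ by (2.4), with $\varrho=\min(1/k,\delta(\Phi(w))/2)$. By Hadamard's inequality and Lemma 2.1,
$$\Theta(w)\le Cn^2\log(k/v).$$
If $v\ge1/2$, we can instead take $\varrho=\min(1/k,r)$ and use (4.1) in each of the $n$ columns. This gives
$$\Theta(w)\le-n\sigma\log^2k+Cn^2\log k.$$
The Poisson kernel of $B_1$ at $w_0$ is bounded above and below, and $\log(1/v)$ is integrable over the circle. So Lemma 3.3 implies that
$$\Theta(w_0)\le-c\,n\sigma\log^2k+Cn^2\log k+Ck^2\int_{B_1}\log\frac2{|w-w_0|}\,|\Phi'(w)|^2\,dA(w).$$

The last integral is at most $Cr^2\log k$. Indeed, on the disc $|w-w_0|<\frac12\operatorname{Im}w_0$ we have $|\Phi'|\le Cr/\operatorname{Im}w_0$. Elsewhere the logarithm is at most $C\log k$, and $\int_{D^+}|\Phi'|^2=|\Phi(D^+)|\le Cr^2$.

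Since $n\le2\sigma$ and $k^2r^2\le n\sigma$, we conclude that
$$\Theta(w_0)\le-c\,n\sigma\log^2k+Cn\sigma\log k.$$
For large $k$ this contradicts (4.2). ∎

### 4.2 Induction over scales

Put $h:=c_0/k$, where $c_0$ is a small absolute constant to be fixed in §4.3. Let $0<\varepsilon<1/2$.

**Lemma 4.3.** *Let $h/4\le R\le\operatorname{diam}B$, and let $\mathcal F$ be admissible on $B(x,2R)$. On a subspace of codimension at most $Ck^{1+2\varepsilon}R$ we have*
$$|u|\le k^{-1}\|u\|\quad\text{on }\Omega\cap B(x,R)\cap\{\delta\ge h\}.$$

*Proof.* Fix $\theta\le1/(4A)$ with $\theta\operatorname{diam}B\le r_0$, and put
$$t_l:=\theta Rk^{-l\varepsilon},\qquad\sigma_l:=k^{1+\varepsilon}R(\log k)^{-2l},$$
$$X_l:=\{z\in\Omega:\ |z-x|<(1+2^{-l-1})R,\ \delta(z)\ge t_l\}.$$
Let $L$ be the first index with $t_L\le h$. Then $L\le1+2/\varepsilon$, so $\sigma_l\ge k^{1+\varepsilon/2}R$ for $l\le L$ and large $k$. We construct nested subspaces $\mathcal F_l$ on which $\sup_{X_l}|u|\le e^{-\sigma_l}\|u\|$.

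For $l=0$, cover $X_0$ by a bounded number of discs of radius $t_0/5$ centred in $X_0$. Require $u$ to vanish to order $C\sigma_0$ at each centre. By (2.4) and (2.6), this defines a suitable $\mathcal F_0$, of codimension at most $Ck^{1+\varepsilon}R$.

Suppose that $\mathcal F_l$ has been constructed, with $l<L$. Cover $X_{l+1}\cap\{\delta<t_l\}$ by at most $C(R/t_{l+1})^2$ discs $B(z,\kappa t_{l+1})$ centred in that set. For each centre,
$$\Omega\cap B(z,At_l)\cap\{\delta\ge t_l\}\subset X_l.$$
So Proposition 4.2 applies to $\mathcal F_l$ with $r=t_l$, $t=\kappa t_{l+1}$ and $\sigma=\sigma_{l+1}$. Let $\mathcal F_{l+1}$ be the intersection of the resulting subspaces. Its codimension in $\mathcal F_l$ is at most
$$C\frac{R^2}{t_{l+1}^2}\cdot\frac{k^2t_l^2}{\sigma_{l+1}}\le Ck^{1+2\varepsilon}R.$$
The remaining points of $X_{l+1}$ lie in $X_l$, so $\mathcal F_{l+1}$ has the required property. Since $L$ is bounded and $e^{-\sigma_L}\le k^{-1}$, the subspace $\mathcal F_L$ proves the lemma. ∎

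### 4.3 Proof of Theorem 4.1

We may enlarge $\gamma$ so that it contains $\partial B$. Put $U:=(\Omega\cap B)\setminus\gamma$. Counting functions are left-continuous, so we may assume that $k^2$ is not an eigenvalue of $U$.

Then $V$ is the direct sum of $H_0^1(U)$ and its $Q_k$-orthogonal complement. The negative index of $Q_k$ is additive over this sum. Hence $N^+(k)-N_U(k)=\dim\mathcal F$, for a space $\mathcal F\subset V$ whose elements solve the Helmholtz equation in $U$ and satisfy

$$\|\nabla u\|\le k\|u\|.\tag{4.3}$$

Here $\|\cdot\|$ is the $L^2(B)$ norm. Comparison with the Neumann problem on $B$ gives $\dim\mathcal F\le Ck^2$. Thus $\mathcal F$ is admissible on every disc in $B\setminus\gamma$.

Cover $\{x\in B:\operatorname{dist}(x,\gamma)\ge h\}$ by Whitney discs $B(x_\nu,R_\nu)$ centred in that set, with $R_\nu=\frac14\operatorname{dist}(x_\nu,\gamma)$. We can do so with at most $CR^{-a}$ of the radii in each interval $[R,2R]$. Apply Lemma 4.3 to each disc. This gives a subspace of codimension at most
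$$Ck^{1+2\varepsilon}\sum_\nu R_\nu\le Ck^{a+2\varepsilon}\log k,$$
on which $|u|\le k^{-1}\|u\|$ at every point of $B$ at distance at least $h$ from $\gamma\cup\partial\Omega$.

Take a grid of squares $S$ of side $h$, and distinguish three cases.

1. If $S$ comes within $h$ of $\gamma$, impose the further condition $\int_{S\cap B}u=0$. There are at most $Ck^a$ such squares. Since $S\cap B$ is convex, $\int_{S\cap B}u^2\le Ch^2\int_{S\cap B}|\nabla u|^2$.
2. Otherwise, if $S$ comes within $h$ of $\partial\Omega$, then $u$ vanishes on a continuum of diameter at least $h$ in the concentric square $7S\subset B$. Hence $\int_Su^2\le Ch^2\int_{7S}|\nabla u|^2$.
3. On all other squares in $B$, $|u|\le k^{-1}\|u\|$.

The constants in the two Poincaré inequalities are absolute. Summing, and using (4.3), we find that every $u$ satisfying all the conditions obeys
$$\|u\|^2\le\big(Cc_0^2+|B|k^{-2}\big)\|u\|^2.$$
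If $c_0$ is small and $k$ is large, then $u=0$. Hence $\dim\mathcal F\le Ck^{a+2\varepsilon}\log k$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

We now return to the original domain $\Omega$ and record two consequences.

**Corollary 4.4.** *Let $\Omega$ be a John domain and put $U:=\Omega\cap B$.*

1. *The jump of $N_U$ at $k$ is $O(k^{1+\varepsilon})$.*
2. *If $\Omega=\mathbb C\setminus K$ is unbounded, then $\xi_K(k)=\dfrac{|K|}{4\pi}k^2+E_U(k)+O(k^{1+\varepsilon})$.*

*Proof.* Let $\gamma\subset U$ consist of two segments meeting at an irrational multiple of $\pi$. No eigenfunction of the connected set $U$ vanishes on $\gamma$, since the leading Taylor term at the junction is a non-zero harmonic polynomial. By the min–max principle, removing $\gamma$ therefore raises every eigenvalue strictly. Thus $N_{U\setminus\gamma}(k+0)\le N_U(k)$, and part 1 follows from Theorem 4.1.

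Part 2 follows from (2.3) and Theorem 4.1 with $\gamma=\partial B$. ∎

## 5 Asymptotics for self-similar scatterers and drums

### 5.1 Expansion over the complex dimensions

Let $s_1,\dots,s_M$ satisfy the OSC, with attractor $\Gamma$ of dimension $1<d<2$.

**Definition 5.1.** Let $1\le a<d$. A bounded open set $U$ is *$a$-tiled* by the IFS if there are disjoint unions

$$U\setminus\gamma_0=U_0\cup\bigcup_{i=1}^I\varphi_i(G),\qquad G\setminus\gamma_1=G_0\cup\bigcup_{m=1}^Ms_m(G).\tag{5.1}$$

Here $G$ is a non-empty bounded open set, $I\ge1$, the $\varphi_i$ are similarities, and $\gamma_0,\gamma_1$ are $a$-cuts. The sets $U_0,G_0$ are open, with $\partial U_0\subset\gamma_0$ and $\partial G_0\subset\gamma_1$.

For scattering by the attractor itself, such a tiling always exists.

**Lemma 5.2.** *For a large enough disc $B$, the set $B\setminus\Gamma$ is $a$-tiled for some $a<d$, with $I=1$ and $\varphi_1$ the identity.*

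*Proof.* By Schief's theorem [20], the OSC holds with a bounded open set $O$ that meets $\Gamma$. Choose a word $v$ and an open disc $D$ with $s_v(O)\subset D\subset O$. The set $O':=\bigcup_ws_w(D)$, the union being over all words including the empty one, also satisfies the OSC.

If $w=w'vw''$ then $s_w(D)\subset s_{w'}(D)$. So the union may be restricted to the set $\mathcal A$ of words that do not contain $v$. The sum of $\rho_w^d$ over the words $w\ne v$ of the same length as $v$ is less than $1$. Hence $\sum_{w\in\mathcal A}\rho_w^a<\infty$ for some $1<a<d$.

Now $\partial O'$ lies in the closure of $\bigcup_{w\in\mathcal A}s_w(\partial D)$. The circles with $\rho_w\ge r$ are covered by $C\sum_{w\in\mathcal A}(\rho_w/r)^a$ discs of radius $r$. The others lie in the sets $s_w(O)$, where $w\in\mathcal A$ is minimal with $\rho_w<r$, and there are at most $Cr^{-a}$ such words. Thus $\partial O'$ is an $a$-cut.

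Take $B\supset\overline{O'}$, and put
$$G:=O'\setminus\Gamma,\qquad\gamma_0:=\partial O'\cup\partial B,\qquad\gamma_1:=\partial O'\cup\bigcup_m\partial s_m(O').$$
Since $\Gamma\subset\overline{O'}$, we have $s_m(O')\setminus\Gamma=s_m(G)$, and (5.1) follows. ∎

For a lattice IFS of span $\Lambda$, let $\mathcal D_a$ be the finite set of solutions of
$$\sum_m\rho_m^\omega=1,\qquad\operatorname{Re}\omega>a,\qquad-\pi/\Lambda<\operatorname{Im}\omega\le\pi/\Lambda,$$
and let $m_\omega$ be the multiplicity of $\omega$. These solutions represent the complex dimensions to the right of $a$. The solution $\omega=d$ is simple, and the others have $\operatorname{Re}\omega<d$.

**Theorem 5.3.** *Let $\Omega$ be a John domain. Suppose that $U:=\Omega\cap B$ is $a$-tiled by a lattice IFS, with $\varphi_1(\Gamma)\subset\partial\Omega$. Then there are continuous $\Lambda$-periodic functions $g_{\omega,l}$ such that, for every $\varepsilon>0$,*

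$$E_U(k)=\sum_{\omega\in\mathcal D_a}\sum_{l=0}^{m_\omega-1}k^\omega(\log k)^l\,g_{\omega,l}(\log k)+O(k^{a+\varepsilon}).\tag{5.2}$$

*The leading coefficient $g_{d,0}$ has positive mean. If $\Omega=\mathbb C\setminus K$ is unbounded, then $\xi_K(k)-|K|k^2/4\pi$ has the same expansion.*

*Proof.* Let $r_i$ be the ratio of $\varphi_i$. Theorem 4.1 with $\gamma=\gamma_0$, together with (2.2) and (5.1), gives

$$E_U(k)=\sum_iE_G(r_ik)+O(k^{a+\varepsilon}).\tag{5.3}$$

By domain monotonicity,
$$0\le N_G(r_1k)-N_{G\setminus\gamma_1}(r_1k)\le N_U(k)-N_{U\setminus(\gamma_0\cup\varphi_1(\gamma_1))}(k).$$
The right-hand side is $O(k^{a+\varepsilon})$ by Theorem 4.1. Hence $E_G(k)=\sum_mE_G(\rho_mk)+O(k^{a+\varepsilon})$. Combining this with (5.3),

$$E_U(k)=\sum_mE_U(\rho_mk)+O(k^{a+\varepsilon}).\tag{5.4}$$

Interpolate $N_U$ linearly between its jump points. By Corollary 4.4, this replaces $E_U$ by a continuous function $\tilde E=E_U+O(k^{1+\varepsilon})$, which also satisfies (5.4). For $0\le\tau\le\Lambda$ put $e_j(\tau):=\tilde E(e^{\tau+j\Lambda})$. Then
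$$\sum_{j\ge0}e_j(\tau)\zeta^j=\frac{Z(\tau,\zeta)}{1-\sum_m\zeta^{\nu_m}},$$
where, by (5.4), $Z$ is jointly continuous and is holomorphic in $|\zeta|<e^{-a\Lambda}$. The zeros of the denominator in this disc are the points $e^{-\omega\Lambda}$, $\omega\in\mathcal D_a$.

Apply Cauchy's formula on the circle $|\zeta|=e^{-(a+\varepsilon)\Lambda}$, with $\varepsilon$ small. Uniformly in $\tau$,
$$e_j(\tau)=\sum_{\omega\in\mathcal D_a}P_\omega(\tau,j)e^{j\omega\Lambda}+O\big(e^{j(a+\varepsilon)\Lambda}\big).$$
Here $P_\omega$ is a polynomial in $j$ of degree less than $m_\omega$, with coefficients continuous in $\tau$. Substituting $j=(\log k-\tau)/\Lambda$ gives (5.2). The coefficients agree at $\tau=0$ and $\tau=\Lambda$, because $e_j(\Lambda)=e_{j+1}(0)$ and the expansion is unique.

For the mean, let $p_U$ be the Dirichlet heat kernel. Then

$$\int_0^\infty E_U(k)\,2tk\,e^{-tk^2}dk=\int_U\Big(\frac1{4\pi t}-p_U(t,x,x)\Big)dx.\tag{5.5}$$

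The integrand on the right is non-negative. For small $t$ it is at least $c/t$ within distance $\sqrt t$ of $\partial\Omega$, since a Brownian bridge started there meets this continuum with probability at least $c$. That part of $U$ contains at least $ct^{-d/2}$ disjoint sets $\varphi_1s_w(G)$ with $\rho_w\asymp\sqrt t$. So (5.5) is at least $ct^{-d/2}$.

By (5.2), the left-hand side of (5.5), multiplied by $t^{d/2}$, is asymptotic to a periodic function of $\log t$. The mean of that function is a positive multiple of the mean of $g_{d,0}$, which is therefore positive.

The statement about $\xi_K$ follows from Corollary 4.4. ∎

Lemma 5.2 and Theorem 5.3 give the following.

**Corollary 5.4.** *Let $\Gamma$ be the attractor of a lattice IFS satisfying the OSC, with $1<d<2$. Suppose that $\mathbb C\setminus\Gamma$ is a John domain, as it is when $\Gamma$ is a quasi-arc. Then*
$$\xi_\Gamma(k)=k^dg(\log k)+O(k^{d'})$$
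*for some $d'<d$, where $g$ is continuous, $\Lambda$-periodic and of positive mean.*

### 5.2 The Koch curve and the Koch snowflake

Let $\Gamma$ be the Koch curve from $0$ to $1$, with the four maps of ratio $1/3$ given in [4]. Let $\Sigma$ be the open snowflake obtained by placing a copy of $\Gamma$ on each side of a unit equilateral triangle. Thus $|\Sigma|=2\sqrt3/5$ and $d=\log4/\log3$.

**Theorem 5.5.** *There is a continuous $1$-periodic function $g$, with positive mean, such that (1.1) holds for every $\varepsilon>0$. Moreover,*
$$\xi_\Gamma(k)=\tfrac13k^d\big[g(\log_3k)+g(\log_3k-\tfrac12)\big]+O(k^{1+\varepsilon}).$$

*Proof.* Let $T$ be the open triangle with vertices $0$, $1$ and $z_*:=\frac12+\frac{\mathrm i\sqrt3}6$. Let $G$ be the part of $T\setminus\Gamma$ below $\Gamma$. Let $G_0$ be the open equilateral triangle with vertices $\frac13$, $\frac23$ and $z_*$. Then $G\setminus\partial G_0$ is the disjoint union of $G_0$ and the four sets $s_m(G)$.

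The curve $\Gamma$ is also the union of two reflected copies of itself, of ratio $1/\sqrt3$, based on the two short sides of $T$. So the part of $T\setminus\Gamma$ above $\Gamma$ consists of two copies of $G$ of ratio $1/\sqrt3$.

We obtain three $1$-tilings.

- Cutting $\Sigma$ along the initial triangle leaves that triangle and three congruent copies of $G$.
- Cutting $B\setminus\overline\Sigma$ along the regular hexagon that bounds the convex hull of $\Sigma$ leaves the outer region and six copies of $G$ of ratio $1/\sqrt3$.
- Cutting $B\setminus\Gamma$ along $\partial T$ leaves the outer region, the set $G$, and two copies of ratio $1/\sqrt3$.

All three come from John domains, and $\mathcal D_1=\{d\}$. Theorem 5.3, applied to $\Sigma$, gives the first line of (1.1). By (5.3),
$$E_G(k)=\tfrac13k^dg(\log_3k)+O(k^{1+\varepsilon}).$$
Since $(\sqrt3)^d=2$, it follows that
$$E_G(k/\sqrt3)=\tfrac16k^dg(\log_3k-\tfrac12)+O(k^{1+\varepsilon}).$$
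Applying (5.3) to the other two tilings, and then Corollary 4.4, gives the formulas for $\xi_{\overline\Sigma}$ and $\xi_\Gamma$. ∎

## References

1. M. V. Berry, *Distribution of modes in fractal resonators*, in Structural Stability in Physics, Springer, 1979, 51–53.
2. J. Bourgain and A. Klein, *Bounds on the density of states for Schrödinger operators*, Invent. Math. 194 (2013), 41–72.
3. J. Brossard and R. Carmona, *Can one hear the dimension of a fractal?*, Comm. Math. Phys. 104 (1986), 103–122.
4. A. M. Caetano, S. N. Chandler-Wilde, X. Claeys, A. Gibbs, D. P. Hewett and A. Moiola, *Integral equation methods for acoustic scattering by fractals*, arXiv:2309.02184.
5. T. Christiansen, *Spectral asymptotics for compactly supported perturbations of the Laplacian on $\mathbb R^n$*, Comm. Partial Differential Equations 23 (1998), 933–948.
6. D. Ferus, K. Leschke, F. Pedit and U. Pinkall, *Quaternionic holomorphic geometry: Plücker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori*, Invent. Math. 146 (2001), 507–593.
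7. J. Fleckinger, M. Levitin and D. Vassiliev, *Heat equation on the triadic von Koch snowflake: asymptotic and numerical analysis*, Proc. London Math. Soc. 71 (1995), 372–396.
8. J. Fleckinger and D. Vassiliev, *An example of a two-term asymptotics for the "counting function" of a fractal drum*, Trans. Amer. Math. Soc. 337 (1993), 99–116.
9. J. Gerling and H.-J. Schmidt, *Three-term asymptotics of the spectrum of self-similar fractal drums*, J. Math. Sci. Univ. Tokyo 6 (1999), 101–126.
10. W. E. Hoffer and M. L. Lapidus, *On complex dimensions and heat content of self-similar fractals*, arXiv:2508.09512.
11. S. Kombrink and L. Schmidt, *Eigenvalue counting functions and parallel volumes for examples of fractal sprays generated by the Koch snowflake*, arXiv:2312.12331.
12. M. L. Lapidus, *Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl–Berry conjecture*, Trans. Amer. Math. Soc. 325 (1991), 465–529.
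13. M. L. Lapidus, *Vibrations of fractal drums, the Riemann hypothesis, waves in fractal media and the Weyl–Berry conjecture*, Pitman Res. Notes Math. 289, Longman, 1993, 126–209.
14. M. L. Lapidus and C. Pomerance, *Counterexamples to the modified Weyl–Berry conjecture on fractal drums*, Math. Proc. Cambridge Philos. Soc. 119 (1996), 167–178.
15. M. Levitin and D. Vassiliev, *Spectral asymptotics, renewal theorem, and the Berry conjecture for a class of fractals*, Proc. London Math. Soc. 72 (1996), 188–214.
16. S. Molchanov and B. Vainberg, *On spectral asymptotics for domains with fractal boundaries*, Comm. Math. Phys. 183 (1997), 85–117.
17. R. B. Melrose, *Weyl asymptotics for the phase in obstacle scattering*, Comm. Partial Differential Equations 13 (1988), 1431–1439.
18. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
19. Yu. Safarov, *Fourier Tauberian theorems and applications*, J. Funct. Anal. 185 (2001), 111–128.
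20. A. Schief, *Separation properties for self-similar sets*, Proc. Amer. Math. Soc. 122 (1994), 111–115.
21. D. R. Yafaev, *Mathematical Scattering Theory: General Theory*, Amer. Math. Soc., 1992.
22. *Counterexamples to the modified Weyl–Berry conjecture on simply connected fractal drums*, arXiv:2612.17027.
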